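\documentclass[reqno,11pt]{amsart}
\usepackage[top=2.0cm,bottom=2.0cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\d{\mathrm{d}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\div{\mathrm{div}\,}
\def\supp{\mathrm{supp}\,}
\def\tr{\mathrm{tr}\,}
\def\cS{\mathcal{S}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cV{\mathcal{V}}
\def\cC{\mathcal{C}}
\def\sG{\mathsf{G}}
\def\sV{\mathsf{V}}
\def\sL{\mathsf{L}}

\begin{document}
\title[Failure of weak stability for NSM with Ohm's law]
{Failure of weak stability for the three-dimensional incompressible Navier-Stokes-Maxwell system with Ohm's law}
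\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the unforced incompressible Navier-Stokes-Maxwell system with Ohm's law in $\R^3$, we construct smooth solutions whose initial data converge strongly in the energy space and whose weak limit is not a weak solution. The magnetic field loses its compactness at a prescribed time, and a defect force which is not a gradient appears in the momentum equation. The limiting data for which this happens are dense in the energy space, and include data with zero velocity and arbitrarily small energy. Thus the compactness theorem underlying Leray's theory is false for this system.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Navier-Stokes-Maxwell system}
A viscous incompressible conducting fluid and its electromagnetic field are described by the Navier-Stokes-Maxwell system with Ohm's law (in brief, NSM):
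\begin{equation}\label{NSM}
\left\{
\begin{array}{ll}
\partial_t u+u\cdot\nabla u-\mu\Delta u+\nabla p=j\times B\,,\qquad & \div u=0\,,\\[2mm]
\partial_t E-\nabla\times B=-j\,, & j=\sigma(E+u\times B)\,,\\[2mm]
\partial_t B+\nabla\times E=0\,, & \div B=0\,.
\end{array}
\right.
\end{equation}
Here $x\in\R^3$, the viscosity $\mu$ and the conductivity $\sigma$ are positive constants, and the speed of light is normalized to one. Smooth solutions satisfy
\begin{equation}\label{energy}
\tfrac12\|(u,E,B)(t)\|^2_{L^2}+\int_0^t\big(\mu\|\nabla u\|_{L^2}^2+\tfrac1\sigma\|j\|_{L^2}^2\big)\,\d s\le\tfrac12\|(u,E,B)(0)\|_{L^2}^2
\end{equation}
with equality. A {\em Leray solution} is a distributional solution which is weakly continuous in time with values in $L^2$ and satisfies \eqref{energy}.

\subsection{Weak solutions and weak stability}
Systems of this type arise as hydrodynamic limits of kinetic equations for plasmas. Their solenoidal and two-fluid versions were derived from the Vlasov-Maxwell-Boltzmann system by Ars\'enio and Saint-Raymond \cite{ASR}. For small classical solutions, the two-fluid limit was justified by Jiang and Luo \cite{JL}, and by Lei and Jiang \cite{LJ} for Landau collisions. As emphasized in \cite{ASR,LJ}, a main obstacle to a large data theory is that the limiting equations have no theory of weak solutions comparable to that of Leray \cite{Leray}.

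Leray's theory rests on {\em weak stability}: if the data of a sequence of solutions of the Navier-Stokes equations converge in $L^2$, then every weak limit of the sequence is a solution. For \eqref{NSM}, the bound \eqref{energy} allows one to pass to the limit in every term except $j\times B$. Two ways of treating this term are discussed in \cite{ASR}.

{\bf (I)} Compensated compactness. Ars\'enio, Ibrahim and Masmoudi \cite[Section 2]{AIM} explained why the classical theory does not apply.

{\bf (II)} Propagation of compactness. One assumes that the initial fields converge strongly, and shows that the fields converge strongly at later times.

The second way has been successful under additional assumptions. Masmoudi \cite{Mas} solved the two-dimensional problem for fields in $H^s$, $s>0$. In three dimensions, Ibrahim and Keraani \cite{IK} and Germain, Ibrahim and Masmoudi \cite{GIM} treated small data. Ars\'enio and Gallagher \cite{AG} obtained Leray solutions when only the electromagnetic field is small in $\dot H^{1/2}$, and axisymmetric solutions were studied in \cite{AHH}. At the level of the energy, Yu \cite{Yu1} recently proved the propagation of compactness in one dimension, and studied compactness and Lorentz defects for a {\em prescribed} velocity in \cite{Yu2}. We refer to \cite{HIS} for a recent account of the problem.

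The purpose of this paper is to show that, in the three-dimensional energy space, both (II) and weak stability itself are false for the coupled system.

\subsection{Notations}
We write $F=(E,B)$, $z=(t,x)$ and $\|\cdot\|=\|\cdot\|_{L^2(\R^3)}$. The spaces $L^\infty(0,T;X)$ and $C([0,T];X)$ are denoted by $L^\infty X$ and $CX$. A solution is {\em smooth} if it belongs to $CH^s$ for all $s$. The set of fields $F\in C_c^\infty(\R^3)$ with $\div B=0$ is denoted by $\mathcal D$, and $e_1,e_2,e_3$ is the standard basis. All constants may depend on $\mu,\sigma,T$. We put
\[
\mathscr AF=(-\nabla\times B,\nabla\times E)\,,\quad
\mathscr C(u)F=(-\sigma(E+u\times B),0)\,,\quad
\mathscr Q(u,F)=\sigma(E+u\times B)\times B\,.
\]
With $\mathcal P$ the Leray projection, the Stokes and Newton potentials are
\[
\cS f(t)=\int_0^te^{\mu(t-s)\Delta}\mathcal Pf(s)\,\d s=\cO*f\,,\qquad
\cN\psi(t,x)=\int_{\R^3}\frac{\psi(t,y)}{|x-y|}\,\d y\,.
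\]
The Oseen kernel $\cO$ and its stationary version $\mathbb G$ are recalled in Lemma \ref{Oseen}. For a scalar function $\psi$, $\cS\psi$ stands for the matrix $\cO*\psi$.

\subsection{Main results.}

\begin{theorem}\label{Main}
Let $u_0\in C_c^\infty(\R^3)$ be divergence free and $\bar F_0\in\mathcal D$. Assume that \eqref{NSM} has a smooth solution on $[0,T]$ with datum $(u_0,\bar F_0)$. Let $t_*\in(0,T)$ and $\delta>0$. Then there exist $F_0\in L^2$ with $\|F_0-\bar F_0\|\le\delta$, and smooth solutions $(u^k,E^k,B^k)$ of \eqref{NSM} on $[0,T]$, with the following properties.
\begin{itemize}
\item[(i).] $u^k(0)=u_0$, and $(E^k,B^k)(0)\to F_0$ strongly in $L^2$.
\item[(ii).] $(u^k,E^k,B^k)(t)\rightharpoonup(u,E,B)(t)$ weakly in $L^2$ for all $t\in[0,T]$, and the limit is a Leray solution on $[0,t_*]$.
\item[(iii).] There is a ball $\mathcal B$ such that, for every $t\in(t_*,T]$,
\[
\liminf_{k\to\infty}\|B^k(t)-B(t)\|_{L^2(\mathcal B)}>0\,.
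\]
\item[(iv).] On $(0,T)$ the limit satisfies Maxwell's equations, Ohm's law and
\begin{equation}\label{defect}
\partial_t u+u\cdot\nabla u-\mu\Delta u+\nabla p=j\times B+\mathfrak f\,,
\end{equation}
where the compactly supported measure $\mathfrak f$ is not a gradient on $(t_*,t)\times\R^3$ for any $t\in(t_*,T]$. In particular, for no such $t$ is $(u,E,B)$ a distributional solution of \eqref{NSM} on $(0,t)$.
\end{itemize}
Moreover, there is a second sequence of smooth solutions satisfying (i) which converges to a Leray solution on the whole of $[0,T]$.
\end{theorem}

One may take $u_0=0$, $\bar F_0=0$ and any $T$. Since every smooth compactly supported datum generates a smooth solution for a short time, we also have the following.

\begin{corollary}
There is a dense set of finite energy data each of which is the strong $L^2$ limit of the data of smooth solutions of \eqref{NSM}, defined on a common time interval, whose weak limit is not a solution.
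\end{corollary}

\begin{remark}
We comment on the scope of Theorem \ref{Main}.
\begin{itemize}
\item By a diagonal argument, any approximation scheme which converges on smooth solutions has the same bad limit, if it is started from the data in (i) with fine enough parameters.
\item The theorem does not disprove the existence of Leray solutions, which remains open. It shows that a construction for general $L^2$ data cannot rest on the energy bound and the strong convergence of the data alone.
\item No regularity of $F_0$ beyond $L^2$ is claimed.
\item The proof uses the component of the current along the direction of a high frequency wave. It does not cover the solenoidal and two-fluid Ohm's laws of \cite{ASR,LJ}.
\end{itemize}
\end{remark}

\subsection{Outline of proofs}
A high frequency beam with direction $\omega$, magnetic polarization $b$ and intensity $\rho$ obeys
\[
(\partial_t+\omega\cdot\nabla)\rho=\sigma(u\cdot\omega-1)\rho\,,\qquad j\times B=-\sigma\rho\,(I-b\otimes b)(u-\omega)\,.
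\]
If $u\cdot\omega$ is positive and not integrable in time along a family of light rays, a beam of vanishing initial energy can grow to a fixed size. There are three difficulties.
\begin{itemize}
\item[i)] Since $u\in L^2H^1$, the rays must occupy a set of small capacity while $u$ is large. But a beam on a set of small capacity drags the fluid with it and stops growing.
\item[ii)] There is no external force. The large velocity must be produced by other beams, of finite total energy, whose force is a friction.
\item[iii)] These beams travel beside the one to be amplified, and must not be amplified themselves.
\end{itemize}
They are overcome as follows.
\begin{itemize}
\item[1)] A force $H$ spread over a fine family of rays changes the velocity on the rays by $MH$, where we call the matrix $M$ the mobility. A bundle which nearly focuses at time $s$ has mobility proportional to $((t-s)^2+\tau^2)^{-1/2}$. Divided by $2\log(1/\tau)$, this kernel is an approximate identity. Hence nested bundles can have a large mobility on a given time interval and none outside it.
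\item[2)] Polarized beams concentrated on tiny discs act like rigid obstacles. They exert a friction $-\sV(u-\omega)$ and their energy changes linearly, not exponentially.
\item[3)] Such obstacles, placed on the bundles of 1), replace $W=u-\omega$ by about $(I-\eta\sG\sV)W$. The matrices $\sG$ and $\sV$ are symmetric and nonnegative, but they do not commute. If the design is slightly rotated at each step, $W$ grows geometrically. A tilt of the discs makes $W\cdot\omega$ grow as well.
\item[4)] The induction hypothesis is stated for a whole class of auxiliary forces. This class contains the force exerted by all later steps, so only qualitative stability is needed. The auxiliary force is removed at the end.
\end{itemize}
Several ingredients are classical. The beams are those of geometric optics \cite{Lax}. The passage from small obstacles to a friction term goes back to Cioranescu and Murat \cite{CM} and Allaire \cite{All}, and the uniform Stokes velocity on an ellipse to Oberbeck \cite{Obe}. Step 1) is in the spirit of Falconer's sets with prescribed projections \cite{Fal}. We prove the versions that we use.

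\subsection{The structure}
Section 2 establishes the stability of strong solutions under concentrated forces. Families of rays with prescribed mobility are built in Section 3, and friction forces are realized by electromagnetic fields in Section 4. The induction is carried out in Section 5, and the limit is taken in Section 6. The Appendix contains the properties of the Oseen kernel and a lemma of linear algebra.

\section{Strong solutions under concentrated forces}

The velocity $u_0$ is fixed from now on. For $F^{in}\in\mathcal D$ and a force $f\in L^\infty L^2$, consider
\begin{equation}\label{forced}
\left\{
\begin{array}{l}
u=\cS f+v\,,\qquad v=e^{\mu t\Delta}u_0+\cS[\mathscr Q(u,F)-u\cdot\nabla u]\,,\\[2mm]
\partial_tF+\mathscr AF=\mathscr C(u)F\,,\qquad F(0)=F^{in}\,.
\end{array}
\right.
\end{equation}
This is \eqref{NSM} with $f$ added to the momentum equation. A solution of \eqref{forced} always means a pair $(u,F)$ which is continuous in time with values in $H^{7/4}\times H^1$.

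The operator $\cS$ maps $L^\infty L^2$ into $CH^{15/8}$, and functions in $H^{7/4}$ are bounded and are multipliers of $H^1$. So Picard iteration gives a unique local solution, which continues as long as $\|u\|_{H^{7/4}}$ is bounded. The support of $F$ spreads with speed at most one. If $f=0$, the usual bootstrap shows that the solution is smooth.

A {\em packet} is a finite sum of beams
\[
\psi(t,x)=\sum_l\phi_l^2(x-t\omega_l)\,,\qquad \phi_l\in C_c^\infty(\R^3;\R)\,,\quad|\omega_l|=1\,,\quad\sum_l\|\phi_l\|^2=1\,,
\]
whose supports in $[0,T]\times\R^3$ are pairwise disjoint. Its {\em rays} are the lines $\gamma(t)=y+t\omega_l$ with $y\in\supp\phi_l$. We regard $\omega$ as a locally constant function near $\supp\psi$.

\begin{lemma}\label{Kato}
For every ray $\gamma$ and $m=0,1$,
\begin{equation}\label{ray}
\int_0^t|\nabla^m\cO(t-s,x-\gamma(s))|\,\d s\le C_0|x-\gamma(t)|^{-1-m}\,.
\end{equation}
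If $\psi$ is a packet, $\cN\psi\le K$ and $|f|\le\psi$, then at every time
\[
\|\cS f\|_{L^\infty}\le C_0K\,,\qquad\|\nabla\cS f\|^2\le CK\,,\qquad\|w\nabla\cS f\|\le CK\|\nabla w\|\quad(w\in H^1)\,.
\]
\end{lemma}
\begin{proof}
Since $|x-\gamma(t)|\le|x-\gamma(s)|+\sqrt{T(t-s)}$, \eqref{ray} follows from Lemma \ref{Oseen}. Integrating over the rays gives $|\cS f|\le C_0\cN\psi$ and $|\nabla\cS f|\le C_0h$, where $h=|x|^{-2}*\psi(t)$. From $|x|^{-2}*|x|^{-2}=C|x|^{-1}$ we get $\|h\|^2\le CK$.

The last bound is a known type of trace inequality, cf. \cite{MV}. Splitting the integral at $|x-x_0|=\frac12\min\{|x_0-y|,|x_0-y'|\}$, one has
\[
\int\frac{\d x}{|x-x_0|\,|x-y|^2|x-y'|^2}\le\frac C{|y-y'|}\Big(\frac1{|x_0-y|}+\frac1{|x_0-y'|}\Big)\,.
\]
Hence $\cN(h^2)\le CK^2$. Schur's test with the function $h$ shows that $h(-\Delta)^{-1}h$ has norm at most $CK^2$ on $L^2$. This is equivalent to $\|hw\|\le CK\|\nabla w\|$.
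\end{proof}

A sequence of forces is called {\em tame} if $f^n=f_1^n+f_2^n$, both terms are supported in a fixed ball, $f_2^n$ is bounded in $L^\infty L^2$, and $|f_1^n|\le C\psi^n$ for packets with $\cN\psi^n\le C$. Weak convergence of forces is meant in the sense of distributions.

\begin{proposition}\label{stab}
Fix $F^{in}\in\mathcal D$. Let $f^n$ be tame and $f^n\rightharpoonup f\in L^\infty L^2$.
\begin{itemize}
\item[(i).] Suppose that \eqref{forced} with force $f^n$ has a solution on $[0,T_n]$, that $T_n\to T_\infty$, and that $v^n$ is uniformly bounded in $H^{7/4}$. Then \eqref{forced} with force $f$ has a solution on $[0,T_\infty]$, and
\begin{equation}\label{conv}
(v^n,F^n)\to(v,F)\quad\text{in }C(H^{7/4}\times L^2)\,,
\end{equation}
where each function is kept constant after its final time.
\item[(ii).] If \eqref{forced} with force $f$ has a solution on $[0,T]$, then so does \eqref{forced} with force $f^n$ for large $n$, and \eqref{conv} holds.
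\end{itemize}
If $f_1^n=0$, then also $\cS f^n\to\cS f$ in $CH^{7/4}$.
\end{proposition}
\begin{proof}
The spatial Fourier transforms of $\cS f^n$ converge locally uniformly in $(t,\xi)$. By Lemma \ref{Kato}, $\cS f^n$ is bounded in $L^\infty H^1$. So $\cS f^n\to\cS f$ in $CH^{1/2}$. If $f_1^n=0$, the bound in $CH^{15/8}$ gives convergence in $CH^{7/4}$.

(i). By Lemma \ref{Kato}, $u^n(t)$ is uniformly bounded in $L^\infty\cap H^1$ and as a multiplier of $H^1$. Gr\"onwall's inequality bounds $F^n$ in $H^1$. Thus $\mathscr Q(u^n,F^n)-u^n\cdot\nabla u^n$ is bounded in $L^2$. It follows that $v^n$ is bounded in $H^{15/8}$, and that $(v^n,F^n)$ is equicontinuous in $H^{7/4}\times L^2$.

The difference of the nonlinear terms for two indices $n,n'$ is bounded by
\[
C\big(\|u^n-u^{n'}\|_{H^{1/2}}+\|F^n-F^{n'}\|\big)\,,
\]
in $H^{-1}$ for the momentum equation and in $L^2$ for Maxwell's equations. Therefore $Y=\|v^n-v^{n'}\|_{H^{1/2}}+\|F^n-F^{n'}\|$ satisfies, on the common interval,
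\[
Y(t)\le C\int_0^t(t-s)^{-3/4}\big(Y(s)+\|\cS f^n(s)-\cS f^{n'}(s)\|_{H^{1/2}}\big)\,\d s\,.
\]
So the sequence is Cauchy in $C(H^{1/2}\times L^2)$, and \eqref{conv} follows by interpolation. The limit solves \eqref{forced}, and $F$ is continuous in $H^1$ by its linear equation.

(ii). Let $T_n$ be the first time when $\|v^n\|_{H^{7/4}}=\|v\|_{CH^{7/4}}+1$, or $T_n=T$ if there is none. By (i) and uniqueness, this value cannot be reached along any subsequence.
\end{proof}

\section{Packets with prescribed mobility}

Let $M(t,\omega)$ be a continuous symmetric nonnegative matrix whose trace does not depend on $\omega$. We say that the packets $\psi^n$ {\em refine $\psi$ with mobility $M$} if, as $n\to\infty$,
\begin{itemize}
\item[(a)] $\psi^n(t)\rightharpoonup\psi(t)$ for all $t$, and the rays of $\psi^n$ lie uniformly within $o(1)$ of rays of $\psi$;
\item[(b)] $\cN\psi^n\le\cN\psi+2\pi\mu\,\tr M(t)+o(1)$ uniformly on $[0,T]\times\R^3$;
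\item[(c)] $\cS\psi^n=\cS\psi+M(t,\omega)+o(1)$ uniformly on $\supp\psi^n\cap\{t\ge t_0\}$, for every $t_0>0$.
\end{itemize}
Mobilities add. Indeed, if each $\psi^n$ is in turn refined with mobility $M'$, then by the continuity of $\cS\psi^n$ a diagonal sequence refines $\psi$ with mobility $M+M'$.

\begin{lemma}\label{response}
Let $\psi^n$ refine $\psi$ with mobility $M$. Let $H^n$ be uniformly bounded and $H^n\psi^n\rightharpoonup h$. Let $z_n=(t_n,x_n)\in\supp\psi^n$ tend to $z=(t,x)$, and let $\bar H\in\R^3$, with $\bar H=0$ if $t=0$. Then
\begin{equation}\label{resp}
\limsup_{n\to\infty}\big|\cS[H^n\psi^n](z_n)-\cS h(z)-M\bar H\big|\le C_1\,\tr M(t)\,\lim_{r\to0}\limsup_{n\to\infty}\,\sup_{z'}|H^n(z')-\bar H|\,,
\end{equation}
where $C_1=2\pi\mu C_0$, and $z'=(t',x')\in\supp\psi^n$ is subject to $|z'-z|\le r$ and $t'\le t_n$.
\end{lemma}
\begin{proof}
By (c) we may subtract $\bar H$ and assume that $\bar H=0$. Split $H^n\psi^n$ with a continuous cutoff which equals one near $z$ and is supported in $|z'-z|\le r$.

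The potential of the outer part converges to that of the outer part of $h$. The jump of the kernel at $t'=t$ is harmless, since the masses are bounded at each time. As $|h|\le C\psi$, this limit tends to $\cS h(z)$ when $r\to0$.

By \eqref{ray}, the potential of the inner part is at most
\[
C_0\sup_{z'}|H^n(z')|\int_{|y-x_n|\le4r}\frac{\psi^n(t_n,y)}{|x_n-y|}\,\d y
\]
for large $n$. By (a), the integral over $|y-x_n|>4r$ tends to $\cN\psi(z)+O(r^2)$. So by (b), the upper limit of the displayed integral is at most $2\pi\mu\,\tr M(t)+O(r^2)$.
\end{proof}

For a $3\times2$ matrix $A$ of rank two, set
\[
\mathbb M(A)=\frac12\int_0^\pi\mathbb G(Ae_\theta)\,\d\theta\,,\qquad e_\theta=(\cos\theta,\sin\theta)\,.
\]
This matrix is positive definite. For $c>0$ and rotations $R$ of $\R^3$ and $R'$ of $\R^2$, one has $\mathbb M(cRAR')=c^{-1}R\,\mathbb M(A)R^T$.

\begin{lemma}\label{discs}
Let $A(t,\omega)=A_0(\omega)+tA_1(\omega)$ be continuous and of rank two, with $\omega^TA_1=0$ and $\tr\mathbb M(A)$ independent of $\omega$. Then every packet has a refinement with mobility $\mathbb M(A)$. If $A_1=0$, the directions of the rays are not changed.
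\end{lemma}
\begin{proof}
{\bf Step 1: one cell.} Fix $\omega$, and let $\varpi$ be the probability measure $(2\pi)^{-1}(1-|p|^2)^{-1/2}\d p$ on the unit disc. The integral of $(1-|p|^2)^{-1/2}$ along any chord equals $\pi$. Since $\mathbb G$ is even and homogeneous of degree $-1$, polar coordinates about $p$ give
\[
\int\mathbb G(A(p-p'))\,\d\varpi(p')=\mathbb M(A)\qquad(|p|<1)\,.
\]
Discs of radius $r$ have $\varpi$-measure $O(r^{3/2})$, so the potentials of the image measure $A_\#\varpi$ are continuous. Taking traces, its Newton potential equals $2\pi\mu\,\tr\mathbb M(A)$ on its support. By the maximum principle it is nowhere larger.

Let $p_m$ run over $\varsigma\mathbb Z^2$, and let $\varpi_m$ be the measure of the square of side $\varsigma$ centered at $p_m$. Take $\phi\in C_c^\infty(\R^3)$ with $\|\phi\|=1$, and put
\[
\varphi(t,y)=\sum_m\varpi_m\,\varsigma^{-3}\phi^2\big((y-A(t)p_m)/\varsigma\big)\,.
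\]
If the support of $\phi$ is small enough, the terms have disjoint supports for all $t\in[0,T]$. The mass of $\varphi(t)$ in a ball of radius $r$ is $O(r^{3/2})$, uniformly in $\varsigma$. So its potentials converge uniformly to those of $A(t)_\#\varpi$ as $\varsigma\to0$. Given $\eps>0$, we fix $\varsigma$ such that
\begin{equation}\label{cell}
\cN\varphi\le2\pi\mu\,\tr\mathbb M(A)+\eps\ \text{ everywhere},\qquad|\mathbb G*_y\varphi-\mathbb M(A)|\le\eps\ \text{ on }\supp\varphi\,.
\end{equation}

{\bf Step 2: many cells.} Divide each beam of $\psi$ at time zero along a grid of cubes of side $1/n$. Replace the part in the cube with center $y$, of mass $0<q\le Cn^{-3}$, by the cell
\[
q^{-2}\varphi\big(t,(x-y-t\omega)/q\big)\,.
\]
Its bumps move with the velocities $\omega+qA_1p_m$, which we normalize to unit length. Since $\omega^TA_1=0$, this displaces them by $O(q^2)$, while the cell has size of order $q$. For large $n$ we obtain a packet $\psi^n$ which satisfies (a).

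At a given point and time, at most one cell is within distance $1/(3n)$. The other cells within distance $r$ contribute $O(r^2)$ to $\cN\psi^n$, and also to $\cS\psi^n$ by \eqref{ray}. Thus all the other cells together contribute $\cN\psi+o(1)$ and $\cS\psi+o(1)$, uniformly.

The Newton potential of the nearest cell is $\cN\varphi+o(1)$, by scaling. If $\gamma$ is one of its rays and $x-\gamma(t)=qy'$, then
\[
q\int_0^t\cO(t-s,x-\gamma(s))\,\d s=\int_0^{t/q^2}\cO(s',y'+qs'\dot\gamma)\,\d s'\longrightarrow\mathbb G(y')\qquad(q\to0)\,.
\]
The convergence is uniform for $t\ge t_0$ and locally uniform in $y'\ne0$, and the left side is at most $C_0/|y'|$. So the Stokes potential of a cell on its own support is $\mathbb G*_y\varphi+o(1)$. By \eqref{cell}, (b) and (c) hold up to $\eps$. A diagonal choice with $\eps\to0$ completes the proof.
\end{proof}

For $\omega$ near $e_3$, let $R_\omega$ be the rotation by the smallest angle which takes $e_3$ to $\omega$.

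\begin{proposition}\label{profile}
Let $A$ be a $3\times2$ matrix with range $e_3^\perp$, and let $0\le\chi\in C_c(0,T)$. Every packet with directions near $e_3$ has a refinement $\psi^n$ with mobility $\chi(t)R_\omega\mathbb M(A)R_\omega^T$. Moreover, there are two refinements $\psi^n_+,\psi^n_-$ with this mobility, supported in disjoint subsets of $\supp\psi^n$, for which \eqref{resp} holds with any $z_n\in\supp\psi^n$.
\end{proposition}
\begin{proof}
For $c,\tau>0$ and $s\in\R$, apply Lemma \ref{discs} to
\[
c^{-1}R_\omega A\begin{pmatrix}t-s&-\tau\\ \tau&t-s\end{pmatrix}\,.
\]
The resulting mobility is $c\,((t-s)^2+\tau^2)^{-1/2}R_\omega\mathbb M(A)R_\omega^T$. On the other hand,
\[
\frac1{2\log(1/\tau)}\int_\R\frac{\chi(s)\,\d s}{\sqrt{(t-s)^2+\tau^2}}\longrightarrow\chi(t)\qquad(\tau\to0)
\]
uniformly in $t$. By taking Riemann sums, $\chi$ is a uniform limit of finite sums of the functions $c\,((t-s)^2+\tau^2)^{-1/2}$. Since mobilities add, a diagonal argument gives $\psi^n$.

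Next let $\vartheta_\pm$ be smooth periodic functions on $\R^3$ with disjoint supports, whose squares have mean one. For fixed $n$, the functions $\vartheta_\pm^2(N(x-t\omega))\psi^n$ are bounded and converge weakly to $\psi^n$ as $N\to\infty$. So their potentials $\cN$ and $\cS$ converge uniformly. We take $N=N(n)$ large and normalize the masses to get $\psi^n_\pm$. Then (a) and (b) hold, and (c) holds on all of $\supp\psi^n$. This is all that the proof of Lemma \ref{response} uses.
\end{proof}

\section{Realization of friction forces by electromagnetic fields}

A {\em medium} consists of a packet $\psi$, a unit vector $b\perp\omega$ for each beam, a constant symmetric matrix $M\ge0$, and a continuous initial intensity $\rho_0>0$. It exerts on the fluid the force $H\psi$, where
\begin{equation}\label{medium}
H=-\sigma\rho\,\Pi(u-\omega+MH)\,,\qquad(\partial_t+\omega\cdot\nabla)\rho=-\omega\cdot H\,,\qquad\rho(0)=\rho_0\,,
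\end{equation}
and $\Pi=I-b\otimes b$. Equivalently,
\begin{equation}\label{V}
H=-\cV_M(\rho)(u-\omega)\,,\qquad\cV_M(\rho)=\big((\sigma\rho)^{-1}I+\Pi M\Pi\big)^{-1}\Pi\,,\qquad0\le\cV_M(\rho)\le\sigma\rho\,.
\end{equation}
For continuous $u$, the equation for $\rho$ is an ordinary differential equation on each ray, with a positive solution on $[0,T]$. The map $u\mapsto H$ depends only on the past, and it is Lipschitz on bounded sets for the uniform norm. So the local theory of Section 2 applies to the {\em problem with the medium}, by which we mean \eqref{forced} with total force $f+H\psi$.

In this section $F^{in}\in\mathcal D$ is fixed, and $\cF$ is a weakly-$\star$ compact subset of $L^\infty((0,T)\times\R^3)$ whose elements are supported in a fixed ball.

\begin{lemma}\label{optics}
Consider a medium with $M=0$ and $\sqrt{\rho_0\psi(0)}\in H^1$. There are fields $P_0^\Lambda\in\mathcal D$, $\Lambda\ge1$, with the following property. Let $f^n\rightharpoonup f$ in $\cF$ and $\Lambda_n\to\infty$. Suppose that the problem with the medium and force $f$ has a solution $(u,F,\rho)$ on $[0,T]$. Then for large $n$, \eqref{forced} with datum $F^{in}+P_0^{\Lambda_n}$ and force $f^n$ has a solution on $[0,T]$. Its velocity tends to $u$ in $CH^{7/4}$, and its field equals
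\begin{equation}\label{wave}
F+\sqrt{2\rho\psi}\,\cos\big(\Lambda_n(\omega\cdot x-t)\big)\,(b\times\omega,b)+o(1)\qquad\text{in }CL^2\,.
\end{equation}
\end{lemma}
\begin{proof}
For each beam choose $a^\Lambda\in C_c^\infty$, supported in a fixed ball, with $a^\Lambda\to\sqrt{2\rho_0}\,|\phi_l|$ in $H^1$ and $\|a^\Lambda\|_{H^2}=o(\Lambda)$. Put
\[
E^\Lambda=e^{i\Lambda\omega\cdot x}a^\Lambda\,b\times\omega\,,\qquad B^\Lambda=(i\Lambda)^{-1}\nabla\times E^\Lambda\,,
\]
and let $P_0^\Lambda$ be the sum of $\mathrm{Re}(E^\Lambda,B^\Lambda)$ over the beams.

Let $T_n$ be the first time when $\|u^n\|_{H^{7/4}}=\|u\|_{CH^{7/4}}+1$, or $T_n=T$. Keep $u^n$ constant after $T_n$. By linearity the field is $F^n+P^n$, where both terms solve Maxwell's equations with velocity $u^n$, and have the data $F^{in}$ and $P_0^{\Lambda_n}$. The contribution of one beam to $P^n$ is $\mathrm{Re}(e^{i\Lambda_n(\omega\cdot x-t)}Z^n)$, where
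\begin{equation}\label{amp}
\partial_tZ^n+\mathscr AZ^n+i\Lambda_n\mathsf KZ^n=\mathscr C(u^n)Z^n\,,\qquad\mathsf K(E,B)=(-\omega\times B-E,\ \omega\times E-B)\,.
\end{equation}
The matrix $\mathsf K$ is constant and symmetric. Hence $Z^n$, as well as $F^n$, is bounded in $L^\infty H^1$. Consequently
\[
h^n=\big(\mathscr Q(u^n,F^n+P^n)-\mathscr Q(u^n,F^n)\big)1_{t\le T_n}
\]
is bounded in $L^\infty L^2$ and supported in a fixed ball. On $[0,T_n]$, the pair $(u^n,F^n)$ solves \eqref{forced} with datum $F^{in}$ and force $f^n+h^n$. By Proposition \ref{stab}, along a subsequence $T_n\to T_\infty$ and $(u^n,F^n)\to(\tilde u,\tilde F)$ in $C(H^{7/4}\times L^2)$.

Let $Z$ be a weak limit of $Z^n$. By \eqref{amp}, it takes values in $\ker\mathsf K=\{(b'\times\omega,b'):b'\perp\omega\}$. If $\Pi_0$ is the orthogonal projection onto this kernel, direct computation gives
\[
\Pi_0\mathscr A\Pi_0=(\omega\cdot\nabla)\Pi_0\,,\qquad\Pi_0\mathscr C(\tilde u)\Pi_0=\tfrac\sigma2(\tilde u\cdot\omega-1)\Pi_0\,.
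\]
Applying $\Pi_0$ to \eqref{amp} and passing to the limit, we find $Z=\sqrt{2\tilde\rho}\,|\phi_l(x-t\omega)|\,(b\times\omega,b)$, where $\tilde\rho$ solves \eqref{medium} with velocity $\tilde u$.

The residual $r=\mathscr C(\tilde u)Z-\partial_tZ-\mathscr AZ$ is a fixed element of $L^\infty L^2$. Since $\mathsf KZ=0$, the energy estimate for $D^n=Z^n-Z$ reads
\[
\|D^n(t)\|^2\le o(1)+C\int_0^t\|D^n\|^2\,\d s+2\,\mathrm{Re}\int_0^t\langle r,D^n\rangle\,\d s\,.
\]
The last term tends to zero uniformly in $t$, because $D^n\rightharpoonup0$. So $Z^n\to Z$ in $CL^2$. It follows that on $(0,T_\infty)$
\[
h^n\rightharpoonup\sum_l\tfrac12\mathscr Q(\tilde u,Z)=\sigma\tilde\rho\psi\,\big((\tilde u-\omega)\times b\big)\times b=-\sigma\tilde\rho\,\Pi(\tilde u-\omega)\psi\,.
\]
By uniqueness $(\tilde u,\tilde F,\tilde\rho)=(u,F,\rho)$ on $[0,T_\infty]$. So the threshold is not reached for large $n$, and the lemma follows.
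\end{proof}

The next lemma transfers a small part of $M$ into the geometry of the packet.

\begin{lemma}\label{transfer}
Consider a medium with packet $\psi$, matrix $M_0+M_1$ and constant $\rho_0$, where $M_0\ge0$. Let $\psi^n$ refine $\psi$ with the constant mobility $M_1$, without change of directions. Let $f^n\rightharpoonup f$ in $\cF$. Suppose that the problem with this medium and force $f$ has a solution $(u,F,\rho)$ on $[0,T]$, with
\[
\rho\le\bar\rho\,,\qquad4C_1\sigma\bar\rho\,\tr M_1\le1\,.
\]
Then for large $n$ the problem with packet $\psi^n$, matrix $M_0$, the same $b,\rho_0$, and force $f^n$ has a solution on $[0,T]$. Moreover $F^n\to F$ in $CL^2$, $\rho^n\le\bar\rho+o(1)$, and $u^n\to u$ uniformly on compact sets disjoint from $\supp\psi$.
\end{lemma}
\begin{proof}
Let $T_n$ be the first time when one of the bounds
\begin{equation}\label{boot}
\|v^n\|_{H^{7/4}}\le\|v\|_{CH^{7/4}}+1\,,\qquad\rho^n\le2\bar\rho\,,\qquad|H^n|\le5\sigma\bar\rho\,(1+\|u\|_{L^\infty_{t,x}})
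\end{equation}
is attained, or $T_n=T$. The total forces, set to zero after $T_n$, are tame by (b). Along a subsequence, $T_n\to T_\infty$ and $H^n\psi^n1_{t\le T_n}\rightharpoonup h$ with $|h|\le C\psi$. Proposition \ref{stab} gives a solution $(\tilde u,\tilde F)$ on $[0,T_\infty]$ with force $f+h$.

Extend $\tilde u$ continuously in time. Let $(\tilde H,\tilde\rho)$ solve \eqref{medium} with velocity $\tilde u$ and matrix $M_0+M_1$, on all parallel rays near each beam. Then
\[
\tilde H=-\cV_{M_0}(\tilde\rho)(\tilde u+M_1\tilde H-\omega)\,,\qquad H^n=-\cV_{M_0}(\rho^n)(u^n-\omega)\,,
\]
and hence, for $t\le T_n$,
\begin{equation}\label{Hdiff}
|H^n-\tilde H|\le2\sigma\bar\rho\,|u^n-\tilde u-M_1\tilde H|+C|\rho^n-\tilde\rho|\,.
\end{equation}
For $t\le T_\infty$ define the bounded function
\[
e(t)=\lim_{r\to0}\limsup_{n\to\infty}\,\sup\big\{|H^n-\tilde H|(z'):\ z'\in\supp\psi^n,\ |t'-t|\le r,\ t'\le T_n\big\}\,.
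\]
We estimate the first term in \eqref{Hdiff} by \eqref{conv} and Lemma \ref{response} with $\bar H=\tilde H(z)$. For the second we use the equation for $\rho$ and Fatou's lemma. This gives
\[
e(t)\le\tfrac12e(t)+C\int_0^te(s)\,\d s\qquad(0<t\le T_\infty)\,.
\]
So $e=0$ for $t>0$. Thus $h=\tilde H\psi$ on $(0,T_\infty)$, and $\rho^n-\tilde\rho\to0$ uniformly. By uniqueness, $(\tilde u,\tilde F,\tilde\rho)=(u,F,\rho)$ on $[0,T_\infty]$.

The first two bounds in \eqref{boot} are therefore not attained for large $n$. Let $L=\limsup_n\sup_{t\le T_n}|H^n|$. Lemma \ref{response} with $\bar H=0$, which includes $t=0$, gives $L\le2\sigma\bar\rho(1+\|u\|_{L^\infty_{t,x}})+L/2$. So the third bound is not attained either, and $T_n=T$. Finally, $\cS[H^n\psi^n]\to\cS h$ uniformly on compact sets disjoint from $\supp\psi$.
\end{proof}

\begin{proposition}\label{realize}
Consider a medium with constant $\rho_0$ and $M=\mathbb M(A)$, where $A$ is constant. Suppose that for every $f\in\cF$ the problem with the medium has a solution on $[0,T]$ with $\rho\le\bar\rho$. Let $K$ be a compact set disjoint from $\supp\psi$, and let $\eps>0$. Then there is a datum in $\mathcal D$ for which \eqref{forced} has a solution $(u',F')$ on $[0,T]$ for every force in $\cF$. For each of these solutions, there is a solution $(u,F)$ of the problem with the medium and some force in $\cF$ such that
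\[
|u'-u|\le\eps\ \text{ on }K\,,\qquad\|F'-F\|_{CL^2}\le3\sqrt{\bar\rho}\,.
\]
\end{proposition}
\begin{proof}
Choose an integer $N\ge8C_1\sigma\bar\rho\,\tr M$. By Lemma \ref{discs}, every packet has a refinement with mobility $M/N=\mathbb M(NA)$. We apply Lemma \ref{transfer} $N$ times, lowering the matrix of the medium by $M/N$ each time.

At each step one index $n$ serves all forces in $\cF$. Otherwise there would be a sequence $f^n$ of exceptions, and a weakly convergent subsequence would contradict the lemma. We take $n$ so large that the bound for $\rho$ increases by at most $\bar\rho/N$, the new packet stays away from $K$, and each new solution is as close as we wish to an old one, uniformly on $K$ for $u$ and in $CL^2$ for $F$.

We end with a medium with zero matrix and $\rho\le2\bar\rho$, to which we apply Lemma \ref{optics} in the same way. The oscillating term in \eqref{wave} has norm at most $\sqrt{8\bar\rho}<3\sqrt{\bar\rho}$.
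\end{proof}

\section{Construction of large velocities along light rays}

Let $A^h,A^t,\sG,\sG',\sV,J,\Omega,\sL,\lambda,\mathsf P$ be as in Lemma \ref{algebra}. The vector $W_*=-\mathsf Pe_3$ satisfies $\sL W_*=\lambda W_*$ and $W_*\cdot e_3>0$. We decompose
\[
W=a(W)W_*+W^\perp\,,\qquad W^\perp\in\ker\mathsf P\,,
\]
so that $a(-e_3)=1$. Give $\ker\mathsf P$ a Euclidean norm $|\cdot|_*$ for which $\sL$ is dissipative. Fix $\theta_0>|(-e_3)^\perp|_*$. Fix also $\theta_\infty\in(0,\theta_0)$ and $c_0>0$ such that $|W^\perp|_*\le\theta_\infty a(W)$ implies $W\cdot e_3\ge c_0|W|$.

For a small $\eta>0$, put
\[
g=1+\tfrac12\lambda\eta\,,\qquad R=e^{\eta\Omega J}\,,\qquad\theta_i=\max\{\theta_0g^{-i/2},\theta_\infty\}\,,
\]
\[
\cC_i=\big\{W:\ \tfrac12g^i\le a(W)\le2^{i+1},\ |W^\perp|_*\le\theta_ia(W)\big\}\,.
\]
Here $R$ is a rotation about $e_3$, and $-e_3$ is an interior point of $\cC_0$. On $\cC_i$ the quantities $|W|$ and $a(W)$ are comparable. In this section, constants do not depend on $i$, $\eta$ or on the number $\kappa_0$ below.

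\begin{lemma}\label{cone}
Given $C_2$, the following holds for small $\eta$ and all $i$. If $W\in\cC_i$ and
$|W'-R(I-\eta\sG\sV)W|\le C_2\eta^2|W|$, then $W'\in\cC_{i+1}$.
\end{lemma}
\begin{proof}
Write $a=a(W)$. Then $W'=(I+\eta\sL)W+O(\eta^2a)$. Hence $a(W')=(1+\lambda\eta+O(\eta^2))a\in[ga,2a]$. Since $\theta_i\ge\theta_\infty$,
\[
|W'^\perp|_*\le(\theta_i+O(\eta^2))a\le g^{1/2}\theta_ia\le g^{-1/2}\theta_i\,a(W')\le\theta_{i+1}a(W')\,.\qedhere
\]
\end{proof}

With $\tau_*=\min\{t_*,T-t_*\}$, we introduce the nested intervals
\[
I_0=[0,T]\,,\qquad I_i=\{|t-t_*|\le\tau_*g^{-i/2}\}\quad(i\ge1)\,,\qquad\iota(t)=\sup\{i:t\in I_i\}\,.
\]
For $\kappa_0>0$ we set
\[
\kappa_{i+1}=\eta^22^{-i}\kappa_i\,,\qquad\beta(t)=\kappa_{\iota(t)+1}\,,\qquad\beta(t_*)=0\,.
\]

\begin{proposition}\label{induction}
If $\eta$ and then $\kappa_0$ are small enough, there exist an open ball $\mathcal B$, data $F_0^i\in\mathcal D$ with $F_0^0=\bar F_0$, and packets $\psi_i$ supported in $[0,T]\times\mathcal B$ with $|\omega-e_3|<\eta$, such that the following holds. For every force in
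\[
\cF_i=\{f:\ |f|\le(\beta(t)+\kappa_i)\psi_i\}\,,
\]
the problem \eqref{forced} with datum $F_0^i$ has a solution $(u,F)$ on $[0,T]$. Moreover:
\begin{itemize}
\item[(i).] At each point of $\supp\psi_i$, with $l=\min\{i,\iota(t)\}$, there is $W\in R^{-l}\cC_l$ such that
\[
u-e_3=W\ \text{ if }l=i\,,\qquad|u-e_3-W|\le(1-2^{-i})\sqrt\eta\,|W|\ \text{ if }l<i\,.
\]
\item[(ii).] Let $\mathcal X_i\subset CL^2$ be the set of the fields $F$ so obtained. Every element of $\mathcal X_{i+1}$ is within $C\sqrt{\kappa_i}$ of $\mathcal X_i$.
\end{itemize}
\end{proposition}
\begin{proof}
The velocity of the solution with datum $(u_0,\bar F_0)$ tends to zero at spatial infinity, uniformly on $[0,T]$. Let $\psi_0$ be one beam with direction $e_3$, placed so far away that $u-e_3$ is interior to $\cC_0$ on its support. Choose $\mathcal B$ containing this beam at all times. By Proposition \ref{stab}, the case $i=0$ holds for small $\kappa_0$. Now assume the case $i$. By (i), $|u|\le C2^i$ on $\supp\psi_i$.

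{\bf Step 1: the packets and the medium.} Put
\[
s_i=\eta2^{-i}\kappa_i\,,\qquad\sG_i=R^{-i}\sG R^i\,,\qquad\sG_i'=R^{-i}\sG'R^i\,,\qquad\sV_i=R^{-i}\sV R^i\,.
\]
Let $0\le\chi\le1$ be continuous, equal to one on $I_{i+1}$, and compactly supported in the interior of $I_i$. Proposition \ref{profile}, applied with $R^{-i}A^h$, gives refinements $\psi^n,\psi_\pm^n$ of $\psi_i$ with mobility
\begin{equation}\label{mob}
\eta s_i^{-1}\chi(t)R_\omega\sG_iR_\omega^T=\eta s_i^{-1}\chi(t)\big(\sG_i+O(\eta)\big)\,.
\end{equation}
On $\psi_-^n$ we place the medium with
\[
M=s_i^{-1}\sG_i'=\mathbb M(s_iR^{-i}A^t)\,,\qquad\rho_0=T\kappa_i\,,\qquad b=R_\omega R^{-i}e_1\,.
\]
As long as $|H|\le\kappa_i/2$, we have $T\kappa_i/2\le\rho\le2T\kappa_i$. Then $s_i/(\sigma\rho)=O(\eta)$, and \eqref{V} gives
\begin{equation}\label{Vi}
\cV_M(\rho)=s_i\big(\sV_i+O(\eta)\big)\,.
\end{equation}

{\bf Step 2: the effect of the medium.} Let $X^n$ be any measurable functions with $|X^n|\le\beta+\kappa_{i+1}$. Consider the problem with datum $F_0^i$, the above medium, and force $X^n\psi_+^n$. Let $T_n$ be the supremum of the times up to which its solution exists and satisfies $|H^n|\le\kappa_i/2$.

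The total forces, set to zero after $T_n$, are tame. Since $\kappa_i/2+\kappa_{i+1}\le\kappa_i$, a subsequence converges weakly to an element of $\cF_i$. Let $(u,F)$ be the corresponding solution. By Proposition \ref{stab} (ii) and uniqueness, for large $n$ the solution $(u^n,F^n)$ extends to the closed interval $[0,T_n]$, and $(v^n,F^n)-(v,F)$ tends to zero there, uniformly in $H^{7/4}\times L^2$.

Let $z_n\in\supp\psi^n$ have times at most $T_n$, and let $z_n\to z=(t,x)\in\supp\psi_i$. Put $W=u(z)-e_3$. If $\chi(t)=0$, Lemma \ref{response} with $\bar H=0$ gives $u^n(z_n)\to u(z)$.

Suppose that $\chi(t)>0$. Then $W\in R^{-i}\cC_i$, so $|W|$ is bounded below. Also $|X^n|\le2\kappa_{i+1}=2\eta s_i$ near time $t$. Let
\[
d=\lim_{r\to0}\limsup_{n\to\infty}\,\sup\big\{|u^n(z')-u(z)|:\ z'\in\supp\psi^n,\ |z'-z|\le r,\ t'\le T_n\big\}\,,
\]
which is finite by Lemma \ref{Kato}. We apply Lemma \ref{response} with $\bar H=0$ to both packets $\psi_\pm^n$. By \eqref{mob} and \eqref{Vi}, this gives $d\le C\eta(|W|+d)$, and hence $d\le C\eta|W|$. Therefore $H^n$ differs from $-s_i\sV_iW$ near $z$ by at most $C\eta s_i|W|$ for large $n$. We apply Lemma \ref{response} again, now with $\bar H=-s_i\sV_iW$ for $\psi_-^n$.

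In both cases we arrive at
\begin{equation}\label{gain}
\big|u^n(z_n)-e_3-(I-\eta\chi(t)\sG_i\sV_i)W\big|\le C\eta^2\chi(t)|W|+o(1)\,.
\end{equation}
In particular $|H^n|\le Cs_i2^i=C\eta\kappa_i<\kappa_i/2$ up to $T_n$, so that $T_n=T$ for large $n$.

{\bf Step 3: conclusion.} The sequences $X^n$ and $z_n$ were arbitrary, and $u$ and $\chi$ are uniformly continuous. So, given $\eps>0$, we can fix one large $n$ with the following property. For every force in $\cF_{i+1}$, defined with $\psi_{i+1}=\psi_+^n$, the problem with the medium is solvable on $[0,T]$. For its solution there is a solution $(u,F)$ of step $i$ such that the fields differ by at most $\eps$ in $CL^2$, and \eqref{gain} holds on $\supp\psi_{i+1}$ with $\eps$ in place of $o(1)$. Here $W$ is the value of $u-e_3$ at a point of $\supp\psi_i$ with the same time. By (a), the conditions on the support and the directions persist.

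Now apply Proposition \ref{realize} with $\cF=\cF_{i+1}$, $K=\supp\psi_{i+1}$ and $\bar\rho=2T\kappa_i$. It gives a datum $F_0^{i+1}$ for which (ii) holds, and \eqref{gain} holds with $2\eps$ in place of $o(1)$. We take $\eps$ small and check (i).

If $t\in I_{i+1}$, then $\chi=1$, and (i) follows from Lemma \ref{cone} after multiplication by $R^{i+1}$. If $t\in I_i\setminus I_{i+1}$, the new value of $u-e_3$ differs from $W\in R^{-i}\cC_i$ by at most $C\eta|W|\le\frac12\sqrt\eta\,|W|$. If $t\notin I_i$, it differs from an old value by at most $2\eps$, which is absorbed by the increase of the factor $1-2^{-i}$.
\end{proof}

\section{Limit of the smooth solutions}

In this section we prove Theorem \ref{Main}. We fix $\eta$ small. By Proposition \ref{induction} (ii) at $t=0$, the data $F_0^k$ converge in $L^2$ to some $F_0$ with $\|F_0-\bar F_0\|\le C\sqrt{\kappa_0}$. We fix $\kappa_0$ so that this is at most $\delta$. From now on constants may depend on $\eta$ and $\kappa_0$, but not on $k$.

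Each $\mathcal X_k$ is compact by Proposition \ref{stab}. Since $\sum\sqrt{\kappa_i}<\infty$, it follows that
\begin{equation}\label{compact}
\textstyle\bigcup_k\mathcal X_k\ \text{ is relatively compact in }CL^2\,.
\end{equation}
Choose $i_0\ge1$ with $\theta_{i_0}=\theta_\infty$, and write $l=\min\{k,\iota(t)\}$. As $\eta$ is small, Proposition \ref{induction} (i) gives, on $\supp\psi_k$ and for all forces in $\cF_k$,
\begin{equation}\label{rate}
|u-\omega|\le C2^l\,,\qquad\text{and}\qquad u\cdot\omega-1\ge\tfrac12c_0|u-\omega|\ge cg^l\quad\text{if }l\ge i_0\,.
\end{equation}

\subsection{The amplified beam}
Let $k>i_0$, and choose a polarization $b$ for each beam of $\psi_k$. For $f\in\cF_k$, let $u$ be the corresponding velocity. On each ray $\gamma$ of $\psi_k$ define
\[
\rho(t,\gamma(t))=\rho_*\exp\Big(-\sigma\int_t^T\big(u(s,\gamma(s))\cdot\omega-1\big)\,\d s\Big)\,,\qquad H=-\sigma\rho\,\Pi(u-\omega)\,.
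\]
By \eqref{rate}, the integrand is bounded below by $-C$. For $i_0<m\le k$, it is at least $cg^{m-1}$ when $\tau_*g^{-m/2}<s-t_*\le\tau_*g^{-(m-1)/2}$. Hence $\rho\le C\rho_*$ everywhere, and
\begin{equation}\label{upper}
\rho\le C\rho_*\exp(-cg^{m/2})\qquad\text{if }t\le t_*+\tau_*g^{-m/2},\ 1\le m\le k\,.
\end{equation}
The first bound in \eqref{rate} gives
\begin{equation}\label{lower}
\rho\ge\rho_*\exp(-C2^{\iota(t)})\qquad\text{if }t>t_*\,.
\end{equation}
Now $\log(1/\kappa_{l+1})=O(1+l^2)$, while $g^{l/2}$ grows exponentially. So we can fix $\rho_*>0$, {\em independent of $k$}, such that
\[
|H|\le C\rho_*2^l\exp(-cg^{l/2})\le\kappa_{l+1}\le\beta(t)+\kappa_k\,.
\]
Thus $f\mapsto H\psi_k$ maps the convex weakly-$\star$ compact set $\cF_k$ into itself. It is continuous by Proposition \ref{stab}. The Schauder-Tychonoff theorem gives a fixed point $f^k=H^k\psi_k$. Let $(\hat u^k,\hat F^k)$ be its solution and $\rho^k$ its intensity.

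This is a solution of the problem with a medium on $\psi_k$, with $M=0$ and $\rho_0=\rho^k(0)$, and with no other force. Since $\hat u^k\in CH^{7/4}$, we have $\sqrt{\rho_0\psi_k(0)}\in H^1$. Lemma \ref{optics} with $\cF=\{0\}$ now provides a smooth solution $(u^k,F^k)$ of the unforced system \eqref{NSM} on $[0,T]$ such that
\begin{equation}\label{close}
\|u^k-\hat u^k\|_{CH^{7/4}}+\|F^k-\hat F^k-P^k\|_{CL^2}\le1/k\,,
\end{equation}
where $P^k=\sqrt{2\rho^k\psi_k}\,\cos(\Lambda_k(\omega\cdot x-t))(b\times\omega,b)$. We take $\Lambda_k$ so large that, for all $t$,
\begin{equation}\label{osc}
\|P^k(t)\|_{H^{-1}}+\Big|\,\|P^k(t)\|^2-2\int\rho^k\psi_k\,\d x\Big|\le1/k\,.
\end{equation}
By \eqref{upper} with $m=k$, we have $P^k(0)\to0$ in $L^2$. This proves (i).

\subsection{The defect force}
By \eqref{energy}, $u^k$ is bounded in $L^\infty L^2\cap L^2H^1$ and $j^k$ in $L^2_{t,x}$. The current $\hat j^k=\sigma(\hat E^k+\hat u^k\times\hat B^k)$ is the weak limit, as $\Lambda\to\infty$, of the currents of the smooth solutions given by Lemma \ref{optics}. So it is also bounded in $L^2_{t,x}$, uniformly in $k$.

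We use the Aubin-Lions lemma, \eqref{compact}, \eqref{close} and \eqref{osc} to extract a subsequence such that
\begin{itemize}
\item $u^k$ and $\hat u^k$ tend to the same $u$, strongly in $L^2_{loc}([0,T]\times\R^3)$ and weakly in $L^2$ at each time;
\item $\hat F^k\to F$ in $CL^2$, and $F^k(t)\rightharpoonup F(t)$ at each time;
\item $f^k$ converges weakly to a measure $\mathfrak f$ supported in $[0,T]\times\overline{\mathcal B}$.
\end{itemize}
Then $j^k$ and $\hat j^k$ converge weakly in $L^2_{t,x}$ to $j=\sigma(E+u\times B)$, and Maxwell's equations pass to the limit. As $\hat B^k$ converges strongly, $\hat j^k\times\hat B^k\rightharpoonup j\times B$. The limit of the momentum equation for $\hat u^k$ is therefore \eqref{defect}.

The norms $\|f^k(t)\|_{L^1}$ are uniformly bounded. By \eqref{rate} and \eqref{upper}, they are at most $C2^k\exp(-cg^{k/2})$ for $t\le t_*$. So $\mathfrak f=0$ on $[0,t_*]$. The energy inequality holds by (i) and lower semicontinuity, which proves (ii).

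For $t>t_*$, the relations \eqref{close}, \eqref{osc} and \eqref{lower} give
\[
\liminf_{k\to\infty}\|B^k(t)-B(t)\|^2_{L^2(\mathcal B)}\ge\rho_*\exp(-C2^{\iota(t)})>0\,,
\]
which proves (iii).

For $t\in I_{i_0}$, \eqref{rate} and $|\omega-e_3|<\eta$ give
\[
H^k\cdot e_3\le H^k\cdot\omega+\eta|H^k|\le-\sigma\rho^k\big(\tfrac12c_0-\eta\big)|\hat u^k-\omega|\le-c\rho^k\,.
\]
Let $\Phi\in C_c^\infty(\R^3)$ be divergence free and equal to $e_3$ on $\mathcal B$. Let $\zeta\ge0$ be any nonzero smooth function supported in the interior of $I_{i_0}\cap(t_*,T)$. By \eqref{lower},
\[
\langle\mathfrak f,\zeta(t)\Phi(x)\rangle\le-c\rho_*\int\zeta(t)\exp(-C2^{\iota(t)})\,\d t<0\,.
\]
A gradient vanishes on such test functions. This proves (iv).

Finally, the solutions of \eqref{forced} with data $F_0^k$ and force $0\in\cF_k$ are smooth solutions of \eqref{NSM} which satisfy (i). By \eqref{compact} their fields converge strongly along a subsequence, so their limit is a Leray solution on $[0,T]$. This finishes the proof of Theorem \ref{Main}.\qed

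\appendix
\section{Appendix}

\begin{lemma}[classical, see e.g. \cite{LR}]\label{Oseen}
The kernel $\cO(t,x)$ of $e^{\mu t\Delta}\mathcal P$ is smooth for $t>0$, and it extends continuously to $t=0$, $x\ne0$. It satisfies $\cO(q^2t,qx)=q^{-3}\cO(t,x)$ and
\[
|\nabla^m\cO(t,x)|\le C_m(|x|+\sqrt t)^{-3-m}\,,\qquad
\int_0^\infty\cO(t,x)\,\d t=\mathbb G(x)=\frac1{8\pi\mu|x|}\Big(I+\frac{x\otimes x}{|x|^2}\Big)\,.
\]
\end{lemma}

\begin{lemma}\label{algebra}
There are $3\times2$ matrices $A^h,A^t$ of rank two, the first with range $e_3^\perp$, and $\Omega\in\R$, with the following property. Put $\sG=\mathbb M(A^h)$, $\sG'=\mathbb M(A^t)$ and $JW=e_3\times W$. Let $\sV$ vanish on $e_1$, and be the inverse of the block $(\sG'_{mn})_{m,n=2,3}$ on $e_1^\perp$. Then
\[
\sL=\Omega J-\sG\sV
\]
has a simple eigenvalue $\lambda>0$, its other eigenvalues have negative real parts, and the spectral projection $\mathsf P$ for $\lambda$ satisfies $\mathsf P_{33}<0$.
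\end{lemma}
\begin{proof}
Let $A^t$ be an isometry onto the plane orthogonal to $\nu=(e_2+e_3)/\sqrt2$. Then $\sG'=(32\mu)^{-1}(3I-\nu\otimes\nu)$, so $\sV_{23}\ne0$.

Let $A^h$ have the columns $e_1+e_2$ and $\eps(e_1-e_2)$. Then $\sG_{13}=\sG_{23}=0$, and $\sG_{12}$ is a positive multiple of
\[
\int_0^\pi\frac{\cos^2\theta-\eps^2\sin^2\theta}{(\cos^2\theta+\eps^2\sin^2\theta)^{3/2}}\,\d\theta\,.
\]
As $\eps\to0$, the part with $\cos^2\theta$ tends to infinity and the other part stays bounded. We fix $\eps>0$ with $\sG_{12}>0$.

The matrix $\sG\sV$ is similar to $\sG^{1/2}\sV\sG^{1/2}$, so it has the simple eigenvalue $0$ and two positive eigenvalues. For small $\Omega$, therefore, $\sL$ has a simple real eigenvalue $\lambda$ near $0$ and two eigenvalues with negative real parts. In particular $p'(\lambda)>0$, where $p(\xi)=\det(\xi-\sL)$.

Let $q(\xi)$ be the upper left $2\times2$ minor of $\xi-\sL$, and put $r(\xi)=\sG_{22}\xi+\sG_{12}\Omega$. Expanding along the last row, one has
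\[
q(\xi)=\xi^2+\Omega^2+\sV_{22}\,r(\xi)\,,\qquad p(\xi)=(\xi+\sG_{33}\sV_{33})\,q(\xi)-\sG_{33}\sV_{23}^2\,r(\xi)\,.
\]
With $D=\sV_{22}\sV_{33}-\sV_{23}^2>0$, this gives $p(0)=\sG_{33}(\sV_{33}\Omega^2+D\,\sG_{12}\Omega)$. For small $\Omega<0$ this is negative, and then $\lambda>0$. Eliminating $r(\lambda)$ from $p(\lambda)=0$, we obtain
\[
(\lambda\sV_{22}+\sG_{33}D)\,q(\lambda)=-\sG_{33}\sV_{23}^2(\lambda^2+\Omega^2)<0\,.
\]
By Cramer's rule, $\mathsf P_{33}$ is the residue $q(\lambda)/p'(\lambda)$ of $((\xi-\sL)^{-1})_{33}$ at $\lambda$, which is negative.
\end{proof}

\end{document}
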